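\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\sel}{\mathfrak{s}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Fr}{\mathrm{Fr}}
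\newcommand{\diag}{\mathrm{diag}}

\begin{document}
\title{Refined trivial zeros and the structure of the Selmer group
of the symmetric square of a Hilbert modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $\mathbf f$ be a Hilbert newform over a totally real field $F$ and let $p$ be an odd prime. The values of the adjoint $L$-function of $\mathbf f$, twisted by the characters of an abelian $p$-extension of $F$, define a Stickelberger element. It has one trivial zero for each prime at which ramification is allowed. Under a parity hypothesis and the Taylor--Wiles hypothesis, we compute its leading term in the augmentation filtration, for any number of primes, up to a smoothing factor independent of the extension. When the residual image is large, we deduce that ratios of twisted $L$-values determine all the elementary divisors of the Bloch--Kato Selmer group of the adjoint representation. This application needs no condition on the level or on the reduction of $\mathbf f$ at $p$.

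\tableofcontents

\section{Introduction}

Greenberg's conjecture on trivial zeros \cite{Gre} concerns a Taylor coefficient of a $p$-adic $L$-function along the cyclotomic $\Z_p$-extension. For Hecke characters and for elliptic curves, Gross \cite{Gro} and Mazur and Tate \cite{MT} predicted something finer: a congruence in the integral group ring of any finite abelian extension, to which tamely ramified primes contribute as well. In this paper we prove a congruence of this kind for the symmetric square of a Hilbert modular form, and we use it to compute a Selmer group.

Let $F$ be a totally real field of degree $d$, with ring of integers $\rr$. For a prime $v$ we write $q_v$ for its norm and $\varpi_v$ for a uniformizer. Fix an odd prime $p$ and an isomorphism $\C\cong\overline{\Q}_p$. Let $\mathbf f$ be a cuspidal Hilbert newform with trivial Nebentypus and even weights $k_\sigma\geq2$, and let $\pi$ be the associated representation of $\mathrm{PGL}_2(\A_F)$. Let $E$ be a sufficiently large $p$-adic field, with ring of integers $\oo$, uniformizer $\varpi$ and residue field $\F$. Let $\rho:G_F\to\mathrm{GL}_2(\oo)$ be the Galois representation of $\mathbf f$, twisted so that its determinant is the cyclotomic character. We put
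\[
V=\mathrm{ad}^0\rho\otimes E,\qquad W=\mathrm{ad}^0\rho\otimes E/\oo .
\]
The adjoint $L$-function $L(s,\Ad)$ is a shift of the symmetric square $L$-function. It is critical and non-zero at $s=0$ and $s=1$. If $\pi_v$ is unramified, let $\alpha_v,\beta_v$ be the roots of $X^2-a_vX+q_v$, where $a_v$ is the eigenvalue of $T_v$ on $\pi_v$. If $\pi_v$ is an unramified twist of the Steinberg representation, let $\alpha_v=\pm1$ be the eigenvalue of $U_v$ and let $\beta_v=q_v/\alpha_v$. In both cases $\mu_v$ is the unramified character with $\mu_v(\varpi_v)=\alpha_v/\beta_v$.

We allow ramification at two kinds of primes. First, we fix a set $S_p$, \emph{possibly empty}, of primes above $p$. For $v\in S_p$ we require that $\pi_v$ be of one of the two types above, that it be nearly ordinary, with $\alpha_v$ the root of smaller valuation, and that the two diagonal characters of $\bar\rho|_{G_{F_v}}$ be distinct. Secondly, we call $v\nmid p$ a \emph{Taylor--Wiles prime} if $\pi_v$ is unramified, $q_v\equiv1\bmod p$ and $\alpha_v^2\not\equiv\beta_v^2\bmod\varpi$. Throughout the paper we assume:
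\begin{itemize}
\item[(H1)] $d$ is even, or $\pi$ is square-integrable at some finite place outside $S_p$;
\item[(H2)] $\bar\rho$ is absolutely irreducible on $G_{F(\mu_p)}$.
\end{itemize}

Let $Q$ be a finite set of Taylor--Wiles primes, let $S=S_p\cup Q$, and suppose that $r=|S|\geq1$. Let $L/F$ be a finite abelian $p$-extension unramified outside $S$. Let $\G$ be its Galois group and $I$ the augmentation ideal of $\oo[\G]$. We define $\Theta=\Theta_{S,L}\in\C[\G]$ by
\begin{equation}\label{Theta}
\chi(\Theta)=\frac{L_S(0,\Ad\otimes\chi^{-1})}{L(0,\Ad)}\prod_{v\in S}\gamma(0,\mu_v\chi_v^{-1})^{-1}
\end{equation}
for all characters $\chi$ of $\G$. Here $L_S$ is the $L$-function without its Euler factors at $S$, and $\gamma$ is Tate's local factor for an additive character of conductor $\rr_v$. The reciprocity maps $\rec_v:F_v^\times\to\G$ send uniformizers to arithmetic Frobenius elements $\Fr_v$. No period occurs in (\ref{Theta}).

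At $\chi=1$ each $v\in S$ contributes one vanishing factor. The product of the remaining factors is $\mathcal E_S=\prod_{v\in S}\mathcal E_v$, where
\[
\mathcal E_v=\Big(1-\frac{\beta_v}{\alpha_v}\Big)\Big(1-\frac{\beta_v}{q_v\alpha_v}\Big)
\]
if $\pi_v$ is unramified, and $\mathcal E_v=-1$ in the Steinberg case. In Section \ref{secReg} we define a finite Selmer group $\Sel$ and a regulator $\Reg_{S,L}\in I^r/I^{r+1}$, both in terms of the Galois cohomology of $W$. The group $\Sel$ depends only on $S_p$, and it is $H^1_f(F,W)$ when $S_p$ is empty. Put $\sel=\varpi^{\mathrm{length}(\Sel)}$.

\begin{theo}\label{MainTh}
After enlarging $E$, there are a finite set of primes $\Sigma$, disjoint from $S_p$, and a Laurent polynomial $P\in\oo[X_v^{\pm1}:v\in\Sigma]$ with $P(1)\neq0$, which have the following property. For every $Q$ disjoint from $\Sigma$ and every $L$ as above, $P(\Fr)\Theta_{S,L}$ belongs to $I^r$, and
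\[
\sel\,P(\Fr)\,\Theta_{S,L}\equiv P(1)\,\mathcal E_S\,\Reg_{S,L}\pmod{I^{r+1}} .
\]
\end{theo}

The factor $P(\Fr)=P((\Fr_v)_{v\in\Sigma})$ is the counterpart of the smoothing by auxiliary primes in \cite{Gro}. It does not depend on $Q$, on $r$ or on $L$, and for this reason it disappears from our second result.

Take $S_p=\emptyset$ and fix a finite set $\Sigma$ containing the one of Theorem \ref{MainTh}. We say that $(Q,L)$ has \emph{level $n$} if $Q\cap\Sigma=\emptyset$, the extension $L/F$ is cyclic of degree $p^n$, and the primes of $\Sigma$ split completely in $L$. For a generator $\gamma_0$ of $\G$ we then write
\[
\Theta_{Q,L}=\sum_{a=0}^{p^n-1}\Theta_a\gamma_0^a,\qquad
\delta(Q,L)=\sum_{a=0}^{p^n-1}\binom{a}{|Q|}\Theta_a .
\]
Thus $\delta(Q,L)$ is an explicit linear combination of the ratios $L(0,\Ad\otimes\chi)/L(0,\Ad)$.

\begin{theo}\label{StrTh}
Assume \textup{(H1)}, that $p\geq7$, and that the image of $\bar\rho$ contains a conjugate of $\SL(\F_p)$. Write
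\[
H^1_f(F,W)\cong\bigoplus_{i\geq1}\oo/\varpi^{e_i},\qquad e_1\geq e_2\geq\cdots\geq0 .
\]
For each $r\geq1$ and all sufficiently large $n$, the sum $e_1+\cdots+e_r$ is the least integer $m\geq0$ such that $\varpi^m\delta(Q,L)$ is integral for all $(Q,L)$ of level $n$ with $1\leq|Q|\leq r$.
\end{theo}

For example, the largest denominator of a first derivative is the exponent of the Selmer group. In this theorem $p$ may ramify in $F$, the weights may exceed $p$, the form may be non-ordinary or even supercuspidal above $p$, and the level need not be minimal.

Let us compare with earlier work. Along the cyclotomic tower, the first derivative of the symmetric square $p$-adic $L$-function was computed by Greenberg and Tilouine for $F=\Q$ in the Steinberg case. Rosso \cite{Ros} treated totally real fields with a single prime above $p$, at which $\mathbf f$ is Steinberg. Dasgupta \cite{Das} treated good ordinary reduction over $\Q$, and \cite{BGW} deals with representations of $\mathrm{GL}_3$ over $\Q$ which are Steinberg at $p$. Tame deformations were used by de Shalit \cite{dS} to study the Mazur--Tate conjecture at one multiplicative prime.

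The \emph{order} of the adjoint Selmer group is related to $L(1,\Ad)$ by the work of Hida and Wiles \cite{Wil}, completed in \cite{DFG,Dim}, under local hypotheses at $p$. Without such hypotheses one has finiteness \cite{All,NT} and the explicit upper bounds of Khare and Patrikis \cite{KhP}. The idea of reading the \emph{structure} of a Selmer group from tame derivatives of $L$-values is due to Kurihara \cite{Kur}, after Kolyvagin; see also \cite{MR,KP}. For the standard $L$-function of an elliptic modular form it relies on Kato's Euler system. We use neither an Euler system nor a main conjecture for the adjoint.

The proof of Theorem \ref{MainTh} compares two sums over the CM quadratic extensions $K/F$ in which all the primes of $S$ split. The first comes from the product of a theta series and an Eisenstein series of half-integral weight, as in \cite{Sh1,Ros}. It is an equivariant form of Zagier's formula \cite{Zag,JZ}, and it writes $\Theta$ as a combination of the Stickelberger elements of the fields $K$. Their leading terms are Gross regulators, by the work of Dasgupta and Kakde and its sequels \cite{DK,BBDS,DKS}.

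The second sum is the new ingredient. We prove a trace formula for the \emph{Jacobian} of the operators $U_v$ with respect to the Nebentypus, and the same Gross regulators appear on its geometric side. The fixed points of a Hecke correspondence are the vertices of $r$-dimensional tori, and the regulators are cup products on these tori. This is inspired by Burghelea's description of the Hochschild homology of group rings \cite{Bur}, and by Spie\ss's use of fundamental classes of unit groups \cite{Spi}.

We do not determine $P$, and we do not prove that the cyclotomic $\mathcal L$-invariant is non-zero. Hypothesis (H1) is needed because the trace formula is proved on a definite quaternion algebra.

Section \ref{secReg} defines the regulator. Section \ref{secQuat} identifies it with a Jacobian of Hecke operators, and Section \ref{secTr} contains the trace formula. Section \ref{secL} treats the $L$-values. Theorems \ref{MainTh} and \ref{StrTh} are proved in Sections \ref{secMain} and \ref{secSel}.

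\section{The Selmer group and the regulator}\label{secReg}

We begin with the arithmetic side of the formula. Write $\G_\oo=\G\otimes\oo=I/I^2$.

For $v\in S$, choose a basis in which $\rho|_{G_{F_v}}$ is upper triangular, with quotient character corresponding to $\alpha_v$. Let $W_v^+\subset W$ consist of the upper triangular matrices. The diagonal characters are residually distinct, so $H^1(F_v,W_v^+)$ injects into $H^1(F_v,W)$. The upper left entry and local class field theory give a map
\[
\ell_v:H^1(F_v,W_v^+)\longrightarrow\Hom(F_v^\times,E/\oo).
\]
For $v\in Q$ the off-diagonal parts of $W$ have no cohomology. In that case $\ell_v$ is an isomorphism, and its source is all of $H^1(F_v,W)$.

Let $\widetilde{\Sel}$ be the module of pairs $(x,(\phi_v)_{v\in S})$, with $x\in H^1(F,W)$ and $\phi_v\in\Hom(\G,E/\oo)$, such that:
\begin{itemize}
\item[i)] for $v\notin S$, the class $x_v$ lies in $H^1_f(F_v,W)$, the image of $H^1_f(F_v,V)$;
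\item[ii)] for $v\in S$, the class $x_v$ lies in $H^1(F_v,W_v^+)$, and $\ell_v(x)=\phi_v\circ\rec_v$ on $\rr_v^\times$.
\end{itemize}
Let $\Sel$ be the submodule on which all the $\phi_v$ vanish.

\begin{lemma}
The module $\Sel$ is finite and depends only on $S_p$. If $S_p=\emptyset$, it is $H^1_f(F,W)$.
\end{lemma}
\begin{proof}
At $v\in Q$ the condition says that $x_v$ is unramified, which gives everything but finiteness. Consider a class in $H^1(F,V)$ satisfying the analogous conditions. At $v\in S_p$ it is a nearly ordinary deformation whose diagonal characters are constant on inertia, so it is de Rham. Since $\pi_v$ is generic, $H^1_g(F_v,V)=H^1_f(F_v,V)$ \cite[Remark 1.2.9]{All}. The class therefore lies in $H^1_f(F,V)$. This space is zero unless $\pi$ has CM by a subfield of $F(\mu_{p^\infty})$ \cite[Theorem 5.4]{NT}, and (H2) excludes that case.
\end{proof}

Let $\X$ be the Pontryagin dual of $\widetilde{\Sel}$. There is an exact sequence
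\[
\G_\oo^S\xrightarrow{\ \jmath\ }\X\longrightarrow\Sel^\vee\longrightarrow0 .
\]
For $v\in S$ define $\eps_v\in\X$ by
\[
\eps_v(x,\phi)=\phi_v(\rec_v\varpi_v)-\ell_v(x)(\varpi_v).
\]
By ii), it does not depend on $\varpi_v$. Fix a decomposition $\Sel^\vee=\bigoplus_{i=1}^g\oo/\varpi^{e_i}$ with $e_1\geq\cdots\geq e_g>0$, and lift its generators to $x_i\in\X$. We can write
\begin{equation}\label{abz}
\varpi^{e_i}x_i=\jmath(b_i),\qquad \eps_v=\sum_ia_{vi}x_i+\jmath(z_v),
\end{equation}
with $a_{vi}\in\oo$ and row vectors $b_i,z_v\in\G_\oo^S$. With $\mathbf e=\diag(\varpi^{e_i})$, we define
\begin{equation}\label{Reg}
\Reg_{S,L}=\det\begin{pmatrix}\mathbf e&-b\\ a&z\end{pmatrix}\in I^r/I^{r+1}.
\end{equation}
The last $r$ columns have entries in $I/I^2$, so this makes sense. Formally it is $\sel\det(z+a\mathbf e^{-1}b)$. Our results hold for any choices in (\ref{abz}).

\begin{lemma}\label{wedge}
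There is $y\in\bigwedge^r\G_\oo^S$ such that $\jmath(y)=\sel\bigwedge_{v\in S}\eps_v$, and such that the image of $y$ under $\det:\bigwedge^r\G_\oo^S\to I^r/I^{r+1}$ is $\Reg_{S,L}$.
\end{lemma}
\begin{proof}
Expand $\bigwedge\eps_v$ by means of (\ref{abz}). Each $x_i$ occurs at most once in each term. After multiplying by $\sel=\prod\varpi^{e_i}$, we can therefore replace each $\varpi^{e_i}x_i$ by $\jmath(b_i)$. The resulting $y$ is the formal expansion of $\sel\bigwedge_v(z_v+\sum_ia_{vi}\varpi^{-e_i}b_i)$, and its determinant is (\ref{Reg}).
\end{proof}

\section{Quaternionic modular forms}\label{secQuat}

In this section we differentiate Hecke operators with respect to the Nebentypus, and we relate their Jacobian to $\Reg_{S,L}$.

\subsection{The level}

By (H1) there is a totally definite quaternion algebra $B/F$, split at $S_p$, such that $\pi$ transfers to $G=B^\times/F^\times$. We denote the transfer again by $\pi$. Let $B^1$ be the group of elements of reduced norm one.

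Choose a prime $v_0\nmid p$ with $\pi_{v_0}$ unramified and $q_{v_0}\not\equiv1\bmod p$. Fix a finite set of primes $\Sigma_0$, disjoint from $S_p$, which contains $v_0$ and generates the class group. We also require $\Sigma_0\cup S_p$ to contain the primes dividing $2p$, the level of $\mathbf f$ or the different of $F$.

For $v\in\Sigma_0$ choose a small torsion-free compact open subgroup $\K_v$ of $G_v$, contained in the image of $B_v^1$. For $v\neq v_0$, let $f_v$ be its characteristic function. Let $f_{v_0}$ be the characteristic function of a double coset of $\K_{v_0}$ made of regular split elements in the image of $B^1_{v_0}$. The character of a principal series does not vanish on the regular split elements close to $1$. We can thus arrange that $f=\bigotimes_{v\in\Sigma_0}f_v$ has non-zero trace on $\bigotimes_{v\in\Sigma_0}\pi_v$. These choices do not depend on $Q$ or $L$.

For $v\in S$ choose $n_v\geq1$ such that $\rec_v$ is trivial on $1+\varpi_v^{n_v}\rr_v$. Let $\Delta_v$ be the image in $G_v$ of the monoid of matrices
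\[
g=\begin{pmatrix}a&b\\c&u\end{pmatrix}\in M_2(\rr_v),\qquad \det g\neq0,\quad c\in\varpi_v^{n_v}\rr_v,\quad u\in\rr_v^\times .
\]
Let $\K_v$ be its group of units. Then $\Delta_v$ is the union, for $j\geq0$, of the double cosets $\Delta_v^j=\K_v\diag(\varpi_v^j,1)\K_v$. The formula
\[
\kappa_v(g)=\rec_v(\det g/u^2)
\]
defines a homomorphism $\Delta_v\to\G$. At the remaining primes put $\K_v=\mathrm{PGL}_2(\rr_v)$, and let $\K=\prod\K_v$. The group $G(F)$ acts freely on $\mathcal Z=G(\A_f)/\K$, with finitely many orbits.

\subsection{Derivatives of Hecke operators}

Put $\nu_v=\prod_{\sigma\mid v}\sigma(\varpi_v)^{k_\sigma/2-1}$ for $v\in S_p$ and $\nu_v=1$ for $v\in Q$. Then $\nu_v\alpha_v$ is a unit for all $v\in S$. Consider the representation $\bigotimes_\sigma\mathrm{Sym}^{k_\sigma-2}\otimes\det^{1-k_\sigma/2}$ of $G(F\otimes\Q_p)$, and multiply the action of $\Delta_v^j$ by $\nu_v^j$. Let $\mathcal V$ be a lattice stable under $\K$ and the $\Delta_v$.

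Let $M$ be the module of modular forms on $G$ of level $\K$ with values in $\mathcal V$. Choose a $G(F)$-equivariant section $z\mapsto\dot z$ of $G(\A_f)\to\mathcal Z$, and representatives $z_i$ of the orbits. Then $M=\bigoplus_i\mathcal V$, and a bi-invariant function $h$ acts by the block matrix
\begin{equation}\label{matrix}
h_{ij}=\sum_{\gamma\in G(F)}h(\dot z_i^{-1}\gamma\dot z_j)\cdot(\dot z_i^{-1}\gamma\dot z_j)|_{\mathcal V}.
\end{equation}
We write $U_v$ for the operator of $\Delta_v^1$. The operator of $\Delta_v^j$ is then $U_v^j$.

Now replace $\mathcal V$ by $\mathcal V\otimes\oo[\G^S]$, where the action of $g\in\Delta_v$ is multiplied by $[\kappa_v(g)]_v$, the element $\kappa_v(g)$ of the $v$-th copy of $\G$. Let $\T$ be the $\oo[\G^S]$-algebra of endomorphisms of $M\otimes\oo[\G^S]$ generated by the resulting operators $T_v$, for $v\notin\Sigma_0\cup S$, and $U_v$, for $v\in S$. It is commutative.

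Modulo the square of the augmentation ideal, $h\in\T$ consists of a constant term $\bar h\in\mathrm{End}(M)$ and of linear terms $D_vh\in\mathrm{End}(M)\otimes\G_\oo$, one for each $v\in S$. They satisfy
\[
D_v(hh')=\bar h\,D_vh'+(D_vh)\,\bar h' .
\]
For a Hecke operator, $D_vh$ is obtained by inserting $\kappa_v(\dot z_i^{-1}\gamma\dot z_j)$ in (\ref{matrix}). Number the elements of $S$ from $1$ to $r$. For $A\in\mathrm{End}(M)$ we define
\[
\Jac(A;h_1,\dots,h_r)=\sum_{w\in\mathfrak S_r}\mathrm{sgn}(w)\,\tr\big(D_1h_{w(1)}\cdots D_rh_{w(r)}\,A\big)\in I^r/I^{r+1},
\]
and we abbreviate $\Jac(A)=\Jac(A;U_1,\dots,U_r)$.

Let $\lambda:\T\to\oo$ be the system of eigenvalues of $\pi$ with $\lambda(U_v)=\nu_v\alpha_v$. It is trivial on $\G^S$.

\begin{prop}\label{JacReg}
There is a non-zero $c_0\in\oo$, independent of $Q$ and $L$, with the following property. If $\bar hA=A\bar h=\lambda(h)A$ for all $h\in\T$, then
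\[
c_0\,\sel\,\Jac(A)=c_0\,\tr(A\bar U_1\cdots\bar U_r)\,\Reg_{S,L}.
\]
\end{prop}
\begin{proof}
Put $\Omega=\Omega_{\T/\oo}\otimes_{\T,\lambda}\oo$. By the Leibniz rule and the cyclicity of the trace, the form $h_1\otimes\cdots\otimes h_r\mapsto\tr(D_1h_1\cdots D_rh_r\,A)$ vanishes on Hochschild boundaries. It is thus defined on $H_r(\T,\oo)$, where $\oo$ is a $\T$-module through $\lambda$. For any commutative algebra, antisymmetrization gives a well-defined map $\bigwedge^r\Omega\to H_r(\T,\oo)$ \cite[Proposition 1.3.12]{Lod}. Hence there is a linear map
\[
J:\textstyle\bigwedge^r\Omega\to I^r/I^{r+1},\qquad J(dh_1\wedge\cdots\wedge dh_r)=\Jac(A;h_1,\dots,h_r).
\]
The elements $[\gamma]_v$ act as scalars. So the pull-back of $J$ to $\bigwedge^r\G_\oo^S$, by the maps $\gamma\mapsto d[\gamma]_v$, is $\tr(A)\cdot\det$.

Next we compare $\Omega$ with $\X$. Let $\mathfrak m$ be the maximal ideal containing $\ker\lambda$. The algebra $\T_{\mathfrak m}$ is flat over $\oo$. It is reduced, because at each $v\in S$ we have selected a simple eigenvalue of $U_v$. Since $\bar\rho$ is absolutely irreducible, there is a representation $\rho_{\mathfrak m}:G_F\to\mathrm{GL}_2(\T_{\mathfrak m})$ with cyclotomic determinant, unramified outside $\Sigma_0\cup S$, and such that $\lambda\rho_{\mathfrak m}=\rho$.

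For $v\in S$ the restriction of $\rho_{\mathfrak m}$ to $G_{F_v}$ is upper triangular. Its quotient character $\delta_v$ satisfies, for every uniformizer $\varpi_v'$,
\begin{equation}\label{LGC}
U_v/\lambda(U_v)=[\rec_v\varpi'_v]_v\cdot(\delta_v/\lambda\delta_v)(\varpi'_v).
\end{equation}
At each point of $\T_{\mathfrak m}[1/p]$ this is local-global compatibility; for $v\mid p$ see \cite{Hid1}. It passes to $\T_{\mathfrak m}$ because the residual characters are distinct.

The dual of $\Omega$ is the module of derivations $\partial:\T_{\mathfrak m}\to E/\oo$. Such a derivation gives a class $x=(\partial\rho_{\mathfrak m})\rho^{-1}$ in $H^1(F,W)$ and homomorphisms $\phi_v(\gamma)=\partial[\gamma]_v$. We have $\ell_v(x)=-\partial\log\delta_v$. Therefore (\ref{LGC}) shows that $(x,\phi)$ satisfies condition ii), and that $\eps_v(x,\phi)=\partial U_v/\lambda(U_v)$.

We claim that $c_0x_v\in H^1_f(F_v,W)$ for all $v\in\Sigma_0$, with $c_0$ independent of $Q$ and $L$. If $v\nmid p$, then $H^1_f(F_v,W)$ has finite index in $H^1(F_v,W)$, since $\pi_v$ is generic. If $v\mid p$, all the forms of level $\K_v$ have Galois representations which become semistable over one fixed extension of $F_v$, with fixed weights. So $\T_{\mathfrak m}$ is an algebra over the corresponding quotient $R_v$ of the local framed deformation ring \cite{Kis}. The module of continuous differentials $\Omega_{R_v/\oo}\otimes\oo$ is finitely generated; let $c_0$ kill its torsion. The restriction of $c_0\partial$ to $R_v$ then lifts to a derivation with values in $E$. The class of this lift lies in $H^1_g(F_v,V)=H^1_f(F_v,V)$, which proves the claim. The same local error terms appear in \cite{KhP}.

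Define $\X'$ like $\X$, but with the weaker condition $c_0x_v\in H^1_f(F_v,W)$ for $v\in\Sigma_0$. We have obtained a map $\X'\to\Omega$ which is compatible with the maps from $\G_\oo^S$ and sends $\eps_v$ to $dU_v/\lambda(U_v)$. The surjection $\X'\to\X$ has kernel killed by $c_0$, and so has $\bigwedge^r\X'\to\bigwedge^r\X$. Hence $c_0J$ induces a linear map on $\bigwedge^r\X$. We conclude by applying it to the identity of Lemma \ref{wedge}.
\end{proof}

\section{A trace formula for the Jacobian}\label{secTr}

We now compute $\Jac$ as a sum over conjugacy classes. Call an operator $h$ on $M$ \emph{admissible} if it is the product of $f\prod_{v\in S}U_v^2$ and of a polynomial over $\oo$ in the $T_v^2$ and the $U_v^2$. We denote by $h^\flat$ the same expression with one factor $U_v$ removed for each $v\in S$.

\subsection{The classical formula}

By (\ref{matrix}) we have $\tr(h)=\sum_\gamma\tr_\gamma(h)$, where $\gamma$ runs over the conjugacy classes of $G(F)$ and
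\[
\tr_\gamma(h)=\sum_{z\in G_\gamma(F)\backslash\mathcal Z}h(\dot z^{-1}\gamma\dot z)\,\tr(\dot z^{-1}\gamma\dot z\mid\mathcal V).
\]
Suppose that $\gamma$ contributes. Its reduced norm is totally positive, is a square at $\Sigma_0$, and has even valuation elsewhere. Its square root thus generates an unramified extension in which $\Sigma_0$ splits. This extension is trivial, so $\gamma$ lifts to an element of $B^1$. Let $2t$ be the reduced trace of a lift. Then $t$ is defined up to sign and determines the class of $\gamma$.

For any $t\in F$ with $1-t^2$ totally positive, let $K_t=F(\sqrt{t^2-1})$. Let $\eta_t$ be its quadratic character and $\mathfrak d_t$ its relative discriminant. Let $p_k$ be the polynomial function of the $\sigma(t)$ which gives the trace of $\bigotimes\mathrm{Sym}^{k_\sigma-2}$ on elements of norm $1$ and trace $2t$.

If $j\geq1$, every element of $\Delta_v^j$ is $\K_v$-conjugate to some $\diag(y,1)$ with $\ord_vy=j$. Indeed, by Hensel's lemma it has a non-unit eigenvalue $y_1$ and a unit eigenvalue $y_2$, and the eigenvectors $(y_1-u,c)$ and $(b,y_2-a)$ are the columns of an element of $\K_v$. This has two consequences for a contributing $\gamma$.
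\begin{itemize}
\item[a)] The primes of $S$ split in $K_t$, and $G_\gamma(F)=K_t^\times/F^\times$. Since $v_0$ also splits, $\mu_p\not\subset K_t$.
\item[b)] For $v\in S$, the set of $z_v\in G_v/\K_v$ with $z_v^{-1}\gamma z_v\in\Delta_v^j$, if non-empty, is a torsor under $G_\gamma(F_v)$ modulo its maximal compact subgroup. We identify $G_\gamma(F_v)$ with $F_v^\times$ by the ratio of the eigenvalues, ordered so that $\gamma$ has positive valuation. The set is then a $\Z$-torsor, and consecutive points have relative position $\Delta_v^1$.
\end{itemize}
Give volume $1$ to $\K$ and to the image of $\widehat{\oo}_{K_t}^\times$. By the class number formula, $G_\gamma(F)\backslash G_\gamma(\A_f)$ has volume $2^{1-d}L(0,\eta_t)$. By b), the orbital integrals at $S$ are $0$ or $1$. Hence
\begin{equation}\label{ES}
\tr(h)=\sum_tL(0,\eta_t)\,O_t(h),
\end{equation}
and $\tr_\gamma(h)$ is the sum of the terms $\pm t$. For a monomial $h=\bigotimes_{v\notin S}h_v\cdot\prod_{v\in S}U_v^{2j_v}$ we have
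\begin{equation}\label{Ot}
O_t(h)=2^{-d}p_k(t)\prod_{v\in S}\nu_v^{2j_v}\mathbf 1_{|t|_v=q_v^{j_v}}\prod_{v\notin S}O_v(t).
\end{equation}
Here $O_v(t)$ is the orbital integral of $h_v$. It is $0$ if $K_t\otimes F_v$ does not embed in $B_v$.

\subsection{Gross regulators}

Let $K/F$ be a CM quadratic extension in which $S$ splits, with $\mu_p\not\subset K$. Choose embeddings $\iota_v:K\to F_v$ for $v\in S$. The $S$-units of $K$ of relative norm one, tensored with $\Z_p$, form a free module of rank $r$. For a basis $u_1,\dots,u_r$ put
\[
o_K=\det(\ord_v\iota_vu_j)\in\Z_p\setminus\{0\},\qquad R_K=\det(\rec_v(\iota_vu_j)-1)\in I^r/I^{r+1}.
\]

\begin{theo}\label{HTF}
Let $h$ be admissible. For each contributing class $\gamma$, with field $K=K_t$, the number $\tr_\gamma(h)/o_K$ lies in $\oo$, and
\[
\Jac(h^\flat)=\sum_\gamma\frac{\tr_\gamma(h)}{o_K}\,R_K .
\]
\end{theo}
\begin{proof}
We may suppose that $h=h^S\prod U_v^{2j_v}$ is a monomial. When $(\dot z^{-1}\dot z')_v\in\Delta_v$, put $c_v(z,z')=\kappa_v(\dot z^{-1}\dot z')$. This function is $G(F)$-invariant and, in additive notation,
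\[
c_v(z,z'')=c_v(z,z')+c_v(z',z'').
\]

Expand $\tr(D_1U_{w(1)}\cdots D_rU_{w(r)}h^\flat)$ by (\ref{matrix}). We obtain a sum over the $G(F)$-orbits of chains $z=z^0,z^1,\dots,z^r,\gamma z$. In such a chain the step from $z^{i-1}$ to $z^i$ belongs to $U_{w(i)}$, and the last step belongs to $h^\flat$. Since $U_v^j$ is a single double coset with multiplicity one, the intermediate points are determined by $z$ and $\gamma$. So we find the terms of $\tr(h)$, each multiplied by $\prod_ic_i(z^{i-1},z^i)$.

Fix $\gamma$, and fix a $G_\gamma(F)$-orbit of components $z^S$ outside $S$. Let $\Lambda$ be the stabilizer of $z^S$. By b), the contributing components at $S$ form a torsor under $\Z^r$, which we identify with $\Z^r$. The chain which starts at $m\in\Z^r$ is
\[
m,\quad m+\mathbf 1_{w(1)},\quad m+\mathbf 1_{w(1)}+\mathbf 1_{w(2)},\quad\dots,
\]
where the $\mathbf 1_i$ are the standard basis vectors. All the points $m$ have the same weight $C\in\oo$ in $\tr_\gamma(h)$.

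Identify $K^\times/F^\times$ with the norm one group by $y\mapsto y/\bar y$. Then $\Lambda$ is a subgroup of finite index of the norm one $S$-units. With the embeddings $\iota_v$ given by b), an element $u\in\Lambda$ acts on $\Z^r$ as the translation by $(\ord_v\iota_vu)_v$. This action is free. Our orbit contributes $C\,|\Z^r/\Lambda|$ to $\tr_\gamma(h)$.

The chains above, for $m\in\Z^r/\Lambda$ and $w\in\mathfrak S_r$, are the top simplices of the standard triangulation of the torus $\mathbb R^r/\Lambda$. The orientation of such a simplex is $\mathrm{sgn}(w)$. Each $c_v$ is a simplicial $1$-cocycle on this torus. By the Alexander--Whitney formula, our orbit contributes to $\Jac(h^\flat)$ the element
\[
C\,\big\langle c_1\cup\cdots\cup c_r,[\mathbb R^r/\Lambda]\big\rangle=C\det\big(c_v(u_j')\big).
\]
Here $u_1',\dots,u_r'$ is a positively oriented basis of $\Lambda$, and $c_v(u)$ is the period of $c_v$ along $u$.

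If $u\in\Lambda$ has all its valuations $\ord_v\iota_vu$ positive, this period is $\kappa_v(\dot z^{-1}u\dot z)$. The $v$-component of $\dot z^{-1}u\dot z$ is $\K_v$-conjugate to $\diag(\iota_vu,1)$, so the period is $\rec_v(\iota_vu)$. Such elements generate $\Lambda$, so the same holds for all $u$.

Finally, the matrix which expresses the $u_j'$ in terms of the $u_j$ has entries in $\Z_p$ and determinant $|\Z^r/\Lambda|/o_K$. The contribution of the orbit is therefore $(C|\Z^r/\Lambda|/o_K)R_K$. Changing one $\iota_v$ changes the signs of both $o_K$ and $R_K$. Summing over the orbits gives the theorem.
\end{proof}

\section{The $L$-function of the adjoint}\label{secL}

The purpose of this section is to deform (\ref{ES}) by a character $\chi$ of $\G$. We use Shimura's integral \cite{Sh1,GJ}. Constants which do not depend on $\chi$ need not be computed, because (\ref{ES}) will determine them.

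\subsection{Theta series and Eisenstein series}

Let $\psi$ be the standard character of $\A_F/F$, and let $\mathfrak b_v$ be the largest ideal on which $\psi_v$ is trivial. We write $n(b)$, $\bar n(b)$, $m(a)=\diag(a,a^{-1})$ and $\mathbf w$ for the usual elements of $\SL$ and for their lifts to the metaplectic group. For the reduced norm $\mathrm N$ we have an orthogonal decomposition $B=F\oplus B^0$. Let $\omega$ denote the Weil representations on the Schwartz spaces of $F$, $B^0$ and $B$.

For $\phi\in\mathcal S(B_v^0)$ put $\Phi_\phi(g)=\omega(g)\phi(0)$. These functions lie in a genuine principal series $I_v(1)$. Let $I_v(\chi_v)$ be the principal series whose inducing character is multiplied by $\chi_v$. For $\chi_v$ unramified, define $\Phi_{\phi,\chi}\in I_v(\chi_v)$ in the Iwasawa decomposition by
\[
\Phi_{\phi,\chi}(n(b)m(a)k)=\chi_v(a)\,\Phi_\phi(n(b)m(a)k).
\]
The space $\mathcal S(F_v)\otimes I_v(\chi_v)$ is a representation of $\SL(F_v)$. To a vector $y=\sum\phi_i\otimes\Phi_i$ we attach the function
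\[
\Psi_y(t,\xi)=\sum_i\phi_i(t)\int_{F_v}\Phi_i(\mathbf wn(b))\,\psi_v(-\xi b)\,db .
\]
A change of variables gives
\begin{equation}\label{Borel}
\Psi_{n(b)m(a)y}(t,\xi)=\psi_v\big(b(t^2+\xi)\big)\,|a|\,\chi_v^{-1}(a)\,\Psi_y(at,a^2\xi).
\end{equation}
At a finite place, every Schwartz function on $F_v^2$ is of the form $\Psi_y$, with the $\Phi_i$ supported on the big cell. We choose vectors $y_v$ as follows.
\begin{itemize}
\item For $v\notin S$, let $y_v$ be the image of a function $\phi_v\in\mathcal S(B_v)$ under $1\otimes(\phi\mapsto\Phi_{\phi,\chi})$. At a real place $\sigma$ take $\phi_\sigma(x)=\tr\,\mathrm{Sym}^{k_\sigma-2}(x)\,e^{-2\pi\mathrm N(x)}$. The polynomial is harmonic, so this is a lowest weight vector of weight $k_\sigma$. At a finite $v\notin\Sigma_0$ take the characteristic function of $M_2(\rr_v)$. At $v\in\Sigma_0$ take an extension of the pull-back of $f_v$ to $B_v^1$. At $v_0$ we choose it supported on elements of trace $2t$ with $t^2-1$ a non-zero square.
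\item For $v\in S$, let $y_v$ be the big cell vector with $\Psi_{y_v}=\Psi^{(1)}$, where
\[
\Psi^{(j)}(t,\xi)=q_v^j\,\chi_v(t)\,\mathbf 1_{|t|=q_v^j}\,\mathbf 1_{\rr_v}(t^2+\xi).
\]
\end{itemize}
For $v\in S$, formula (\ref{Borel}) shows that $y_v$ is fixed by $n(\mathfrak b_v)$ and $m(\rr_v^\times)$. It also shows that the operator
\[
U_v'=\sum_{b\in\mathfrak b_v/\varpi_v^2\mathfrak b_v}n(b)m(\varpi_v)
\]
sends $\Psi^{(j)}$ to $\Psi^{(j+1)}$.

Write $\bigotimes_vy_v=\sum\phi_i\otimes\Phi_i$, and extend the $\Phi_i$ to sections for $\chi|\cdot|^s$. At $S$ we do this by keeping their restrictions to $\mathbf wn(F_v)$ fixed. Let
\[
\mathcal H_\chi(g,s)=\sum_i\theta(g,\phi_i)\,E(g,s,\Phi_i)
\]
be the corresponding sum of products of theta series and Eisenstein series.

We shall use the local Siegel--Weil formula, which follows from Fourier inversion. If $\chi_v=1$, $v\notin S$ and $\xi\neq0$, then $\Psi_{y_v}(t,\xi)$ is a non-zero constant times the integral of $\phi_v(t+x)$ over $\{x\in B_v^0:\mathrm N(x)=\xi\}$ for the Leray measure.

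\begin{lemma}
The function $\mathcal H_\chi(g,s)$ is regular at $s=0$. Its value $\mathcal H_\chi$ is a holomorphic modular form of weight $k$ on $\SL(\A_F)$.
\end{lemma}
\begin{proof}
By strong approximation it is enough to consider archimedean $g$. At $v\in S$ we can take the $\Phi_i$ so that both $\Phi_i(1)$ and the Whittaker integral for $\xi=0$ vanish. The constant terms of the Eisenstein series are then zero.

The coefficient of index $\xi\neq0$ is a product of entire local factors and of a quotient of partial $L$-functions $L(1+s,\eta\chi)/L(2+2s,\chi^2)$, where $\eta$ corresponds to $F(\sqrt{-\xi})$ \cite{Sh2,KY}. As $\chi$ has odd order, a pole at $s=0$ requires that $\chi=1$ and that $-\xi$ be a square, and it is then simple. In that case $B_v^0$ does not represent $\xi$ at any place where $B$ ramifies, so the local factor at such a place vanishes at $s=0$.

There are at least two such places. The Eisenstein series therefore remain regular if we change the section at one real place. The lowering operator at that place sends our section to $s$ times a holomorphic section, so it kills $\mathcal H_\chi$.
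\end{proof}

\subsection{A Hecke operator}\label{sech}

For $v\notin\Sigma_0\cup S$, restriction of functions identifies $\C[T_v^2]$ with the spherical Hecke algebra of $\SL(F_v)$. For $v\in\Sigma_0$, choose a compact open subgroup $\K_v'$ of $\SL(F_v)$ which fixes $y_v$ for all unramified $\chi_v$. Consider the systems of eigenvalues of the $T_v^2$ which occur in weight $k$:
\begin{itemize}
\item on $G$, in level $\K_v$ at $\Sigma_0$, Iwahori level at $S_p$ and maximal level elsewhere;
\item in holomorphic cusp forms on $\SL$, in level $\K'_v$ at $\Sigma_0$, Iwahori level at $S_p$ and maximal level elsewhere;
\item in Eisenstein series on $\SL$ of level $\K_v'$ at $\Sigma_0$, with characters unramified elsewhere.
\end{itemize}
They are finite in number. By multiplicity one for $\SL$ \cite[\S4.1]{Ram}, those which agree with $\lambda$ at almost all primes come from twists of $\pi$, or from its $L$-packet on $\SL$. Choose a polynomial $T$ in the $T_v^2$, with coefficients in $\oo$, which vanishes on all the other systems and has $\lambda(T)\neq0$.

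Let $\pi_1,\dots,\pi_m$ be the distinct twists of $\pi$ by quadratic characters unramified at the finite places outside $\Sigma_0$. Choose polynomials $t_i$ in the $T_v$, and a non-zero $c_1\in\oo$, such that $t_i$ acts on $\pi_j$ by $c_1\delta_{ij}$. Let $\Sigma$ be the union of $\Sigma_0$ and of the primes which occur in $T$ and the $t_i$. None of this depends on $Q$ or $L$. From now on $Q\cap\Sigma=\emptyset$.

Put $R_v(Y)=Y-\nu_v^2\beta_v^2$ for $v\in S_p$, and $R_v(Y)=(Y-\beta_v^2)(Y-1)(Y+q_v)$ for $v\in Q$. In both cases $R_v(\nu_v^2\alpha_v^2)$ is a unit. For $N$ large in terms of $S$ and $L$, we define
\[
h=fT\prod_{v\in S}U_v^{2N}R_v(U_v^2),\qquad
h'=T\prod_{v\in S}\nu_v^{2N}(U_v')^{N-1}R_v(\nu_v^2U_v').
\]
The operator $h$ is admissible, and $h'$ acts on $\mathcal H_\chi$.

The image of a high power of $U_v$, or of $U_v'$, maps isomorphically onto the part of the Jacquet module fixed by the compact torus \cite[\S4]{Cas}. So only representations with Iwahori-fixed vectors at $S$ survive. If such a representation is not spherical at $v\in Q$, the eigenvalue of $U_v^2$ or $U_v'$ is $1$ or $-q_v$, and $R_v$ kills it. The second value occurs only for $\SL$. By the choice of $T$ we obtain the following facts.
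\begin{itemize}
\item[(A)] On $M$, the operator $h^\flat$ is supported on the $\pi_i$, and at $v\in S$ on the eigenline where $U_v^2=\nu_v^2\alpha_v^2$. Thus $c_1h^\flat=\sum_it_ih^\flat$, and each $t_ih^\flat$ satisfies the hypothesis of Proposition \ref{JacReg} for $\pi_i$.
\item[(B)] We have $\tr(h)\in c_2\oo^\times$, where $c_2=m\,\lambda(T)\,\tr\,\pi(f)$ is non-zero and independent of $Q$ and $L$.
\item[(C)] The form $h'\mathcal H_\chi$ lies in the $L$-packet of $\pi$. At $v\in S$, the operator $h'$ factors there through the quotient of the Jacquet module on which $m(a)$ acts by $\mu_v(a)|a|$.
\end{itemize}

\subsection{The Fourier coefficient}

We compute the $\psi$-Whittaker coefficient $a(\chi)$ of $h'\mathcal H_\chi$ at the identity. By linearity we may suppose here that $h$ is a monomial. For finite $v\notin S$, let $\Psi_v$ be the function attached to $y_v$, or to $h_vy_v$ if $v\in\Sigma\setminus\Sigma_0$.

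\begin{lemma}\label{local}
Let $v\notin S$ be finite, $X=\chi_v(\varpi_v)$ and $\xi=1-t^2\neq0$. There is a Laurent polynomial $O_v(t,X)$ with $O_v(t,1)=O_v(t)$ such that
\[
\Psi_v(t,\xi)=C_v\,|\xi/\mathfrak d_t|_v^{1/2}\,L_v(1,\eta_t\chi)\,O_v(t,X).
\]
For $v\notin\Sigma$ we have $C_v=L_v(2,\chi^2)^{-1}$, and the coefficients of $O_v(t,X)$ are integers. For $v\in\Sigma$ the number $C_v$ is a non-zero constant, and the coefficients lie in a finitely generated subgroup of $\C$ independent of $t$.
\end{lemma}
\begin{proof}
The quadric $\mathrm N(x)=\xi$ is empty or is a single orbit $G_\gamma(F_v)\backslash G_v$. Its Leray measure is a constant times $|\xi/\mathfrak d_t|^{1/2}L_v(1,\eta_t)$ times the quotient measure of Section \ref{secTr}. One sees this by computing the volume of the units of $K_t\otimes F_v$ in the basis $1,\sqrt{-\xi}$. Moreover, $\omega(h_v)\phi_v$ restricts to $h_v$ on $B_v^1$ for $v\in\Sigma\setminus\Sigma_0$, by Eichler's commutation relation \cite{Ral}. With the local Siegel--Weil formula, this gives the case $X=1$.

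Let $v\notin\Sigma$. Then $\Psi_v$ vanishes unless $t\in\rr_v$. For such $t$ write $|\xi/\mathfrak d_t|=q_v^{-2l}$. The standard computation of the Fourier coefficients \cite{Sh2,KY} gives
\[
O_v(t,X)=\sum_{i=0}^lq_v^{l-i}X^{2i}-\eta_t(v)\sum_{i=0}^{l-1}q_v^{l-1-i}X^{2i+1}.
\]

Let $v\in\Sigma$. By (\ref{Borel}) we may ignore $h_v$. The variable $t$ stays in a compact set, and only finitely many functions $\phi=\phi_v(t+\cdot)$ occur. There are also only finitely many possibilities for $|\mathfrak d_t|$ and for the polynomial $L_v(1,\eta_t\chi)^{-1}$. So it is enough to bound the coefficients of
\[
|\xi|^{-1/2}\int\Phi_{\phi,\chi}(\mathbf wn(b))\,\psi_v(-\xi b)\,db .
\]
For $j>0$, the coefficient of $X^j$ comes from the region $|b|=q_v^j$. For each fixed $j\geq0$ it is $|\xi|^{-1/2}$ times a Schwartz function of $\xi$. For large $j$ we have $\Phi_\phi(\mathbf wn(b))=\phi(0)\epsilon(b)|b|^{-3/2}$, where $\epsilon(b)$ depends only on the square class of $b$. The coefficient is then
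\[
(q_v^j|\xi|)^{-1/2}\,\phi(0)\int_{\rr_v^\times}\epsilon(\varpi_v^{-j}u)\,\psi_v(-\xi\varpi_v^{-j}u)\,du .
\]
The last integral takes finitely many values, and it vanishes when $q_v^j|\xi|$ is large. So all the coefficients lie in a finitely generated $\Z[q_v^{1/2}]$-module.
\end{proof}

Let $\mathsf O_t\in\C[\G]$ be obtained from (\ref{Ot}) by replacing $O_v(t)$ with $O_v(t,\Fr_v)$ and by multiplying by $\prod_{v\in S}\rec_v(t)$. Extend this definition linearly to our $h$. The augmentation of $\mathsf O_t$ is $O_t(h)$. Only finitely many $\mathsf O_t$ are non-zero, and for these the primes of $S\cup\{v_0\}$ split in $K_t$.

The number $p_k(t)\prod\nu_v^{2j_v}$ has bounded denominator, because $\varpi_v^{j_v}t$ is a unit at $v\in S_p$ and $t$ is bounded at the other primes above $p$. By Lemma \ref{local}, after enlarging $E$ there is a non-zero $c_3\in\oo$, independent of $Q$, $L$ and $N$, such that
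\begin{equation}\label{bounded}
c_3\mathsf O_t\in\oo[\G]\qquad\text{for all }t .
\end{equation}

Now $a(\chi)$ is the sum over $t\in F$ of the products of the local functions $\Psi$ at $(t,1-t^2)$. At the real places we get a constant times $|\xi|_\infty^{1/2}p_k(t)$ if $\xi$ is totally positive, and $0$ otherwise. At $v\in S$ we have $q_v^{j_v}=|\xi|_v^{1/2}$. The factors $|\xi|_v^{1/2}$ cancel by the product formula. By the functional equation, $N_{F/\Q}(\mathfrak d_t)^{1/2}$ is a constant multiple of $L(0,\eta_t)/L_S(1,\eta_t)$. Therefore
\begin{equation}\label{geom}
L_{S\cup\Sigma}(2,\chi^2)\,a(\chi)=C\sum_t\chi(\mathsf O_t)\,L(0,\eta_t)\,\frac{L_S(1,\eta_t\chi)}{L_S(1,\eta_t)},
\end{equation}
with $C\neq0$ independent of $\chi$.

\subsection{The Petersson product}

We now compute $a(\chi)$ spectrally. Put
\[
\mathcal A(\chi)=L_S(1,\Ad\otimes\chi)\prod_{v\in S}\gamma(0,\mu_v^{-1}\chi_v^{-1}).
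\]

\begin{prop}\label{Zagier}
There are Laurent polynomials $Z,Z'$ in $(X_v)_{v\in\Sigma}$, independent of $Q$ and $L$ and with $Z(1)=Z'(1)=1$, such that for all $\chi$
\[
Z'(\chi(\Fr))\sum_t\chi(\mathsf O_t)\,L(0,\eta_t)\,\frac{L_S(1,\eta_t\chi)}{L_S(1,\eta_t)}
=\tr(h)\,Z(\chi(\Fr))\,\frac{\mathcal A(\chi)}{\mathcal A(1)} .
\]
\end{prop}
\begin{proof}
By (C), only the $\psi$-generic member $\Pi$ of the $L$-packet of $\pi$ contributes to $a(\chi)$. For $v\in S$ choose $l$ so large that $\K_v'=\bar n(\varpi_v^l\rr_v)\,m(\rr_v^\times)\,n(\mathfrak b_v)$ is a group which fixes $y_v$ for all $\chi$. On the vectors of $\Pi$ of weight $k$ and level $\K'$, the Whittaker functional composed with $h'$ is a pure tensor. Hence
\[
a(\chi)=\int_{\SL(F)\backslash\SL(\A_F)}\mathcal H_\chi(g)\,\varphi(g)\,dg
\]
for a pure tensor $\varphi$ in the contragredient of $\Pi$, independent of $\chi$. Up to scalars, its components outside $S$ do not depend on $Q$ or $L$, and they are spherical outside $\Sigma_0$. For $v\in S$, let $\mathfrak l_v$ be the functional on $\Pi_v$ given by the quotient in (C). Then $\varphi_v$ is a multiple of the average of $\mathfrak l_v$ over $\bar n(\varpi_v^l\rr_v)$.

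Unfolding the Eisenstein series and the theta series gives the product of the local integrals
\[
\int_{n(F_v)\backslash\SL(F_v)}\mathcal W_v(g)\sum_i\omega(g)\phi_i(1)\,\Phi_i(g)\,dg,
\]
where $\mathcal W_v$ is the Whittaker function of $\varphi_v$. They converge at $s=0$, and the product is understood by analytic continuation. At the real places they do not depend on $\chi$. At $v\notin\Sigma_0\cup S$ they equal $L_v(1,\Ad\otimes\chi)/L_v(2,\chi^2)$. At $v\in\Sigma_0$ they are fixed rational functions of $\chi_v(\varpi_v)$, regular on the unit circle.

Let $v\in S$. Put $\phi_\chi=\chi_v\mathbf 1_{|t|=q_v}$, and let $\widehat\phi_\chi$ be its Fourier transform for $\psi_v(2\,\cdot)$. For $g=m(a)\mathbf wn(b)$ the sum in the integrand is, up to constants,
\[
\chi_v(a)|a|^2\iint\Psi^{(1)}(t,\xi)\,\psi_v\big(2at+b(t^2+\xi)\big)\,dt\,d\xi
=\chi_v(a)|a|^2\,\widehat\phi_\chi(a)\,\mathbf 1_{\mathfrak b_v}(b).
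\]
The measure is $|a|^{-2}d^\times a\,db$, and $\varphi_v$ is fixed by $n(\mathfrak b_v)$. Up to a constant, the vector $m(a)\mathbf w\varphi_v$ is $\mu_v(a)|a|$ times the average of $\mathbf w\mathfrak l_v$ over $n(a^2\varpi_v^l\rr_v)$. The Whittaker functional takes the same value on all these averages, as long as $a^2\varpi_v^l\in\mathfrak b_v$. For large $l$ this holds on the support of every $\widehat\phi_\chi$. So the local integral is a constant times
\[
\int\widehat\phi_\chi(a)\,\mu_v\chi_v(a)\,|a|\,d^\times a .
\]
By Tate's local functional equation, this is a constant times $\chi_v(a_0)\,\gamma(0,\mu_v^{-1}\chi_v^{-1})$. Here $a_0\in F_v^\times$ accounts for the change of additive character.

We have shown that the sum in (\ref{geom}) equals $C'\chi(\gamma_1)Y(\chi(\Fr))\mathcal A(\chi)$. In this formula $C'$ is independent of $\chi$, the element $\gamma_1$ lies in $\G$, and $Y$ is a fixed rational function of $(X_v)_{v\in\Sigma}$, regular on the unit torus. We replace every $\mathsf O_t$ by $\gamma_1^{-1}\mathsf O_t$; this affects neither its augmentation nor (\ref{bounded}), and the proposition refers to this normalization.

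For $\chi=1$ the sum is $\tr(h)$ by (\ref{ES}), and it is non-zero by (B). Hence $Y(1)\neq0$, and $C'$ is determined. It remains to write $Y/Y(1)=Z/Z'$.
\end{proof}

\section{A formula for the leading term}\label{secMain}

We now put the two formulae together. The link between them is the refined class number formula for CM extensions, which we recall.

\begin{theo}\label{Gross}
Let $K/F$ be a CM quadratic extension with character $\eta$. Suppose that $S$ splits in $K$ and that $\mu_p\not\subset K$. Define $\theta_K$ by $\chi(\theta_K)=L_S(0,\eta\chi^{-1})$ for all characters $\chi$ of $\G$. Then $\theta_K\in I^r$, the number $L(0,\eta)/o_K$ lies in $\Z_p$, and
\[
\theta_K\equiv\frac{L(0,\eta)}{o_K}\,R_K\pmod{I^{r+1}}.
\]
\end{theo}

This is the minus $p$-part, for the tower $LK/K/F$, of the higher rank integral Gross--Stark conjecture. It follows, by \cite[Theorem 1.1]{BKS}, from the minus part of the equivariant Tamagawa number conjecture. The latter is proved in \cite{BBDS}, using \cite{DK}, and in \cite{DKS}, where this consequence is recorded. These references include a smoothing factor $1-\eta(v)q_v\Fr_v^{-1}$ at an auxiliary prime. Since $\mu_p\not\subset K$, we can choose $v$ with $\eta(v)q_v\not\equiv1\bmod p$. The factor is then a unit of $\Z_p[\G]$, and the congruence condition at $v$ does not change the minus $p$-part of the $S$-units.

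\begin{proof}[Proof of Theorem \ref{MainTh}]
Let $\Xi$ be either $\eta_t$ or $\Ad$. As $\chi$ is totally even and unramified outside $S$, the functional equation has the form
\[
L_S(s,\Xi\otimes\chi^{-1})=A_\Xi(s)\,\chi(\gamma_\Xi)\prod_{v\in S}\gamma(s,\Xi_v\otimes\chi_v^{-1})\cdot L_S(1-s,\Xi\otimes\chi).
\]
Here $\gamma_\Xi\in\G$, and $A_\Xi$ is independent of $\chi$ and is finite and non-zero at $s=0$. For $v\in S$ the character $\eta_{t,v}$ is trivial. The factor of $\Ad_v$ is the product of those of $\mu_v$, $1$ and $\mu_v^{-1}$, also in the Steinberg case. With $\mathfrak g(\chi)=\prod_{v\in S}(1-q_v^{-1})\gamma(0,\chi_v^{-1})$, we obtain
\begin{align*}
\chi(\theta_{K_t})&=\chi(\gamma_{\eta_t})\,\mathfrak g(\chi)\,L(0,\eta_t)\,\frac{L_S(1,\eta_t\chi)}{L_S(1,\eta_t)},\\
\chi(\Theta)&=\chi(\gamma_{\Ad})\,\mathfrak g(\chi)\,\mathcal E_S\,\frac{\mathcal A(\chi)}{\mathcal A(1)} .
\end{align*}
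To check the constants, take $\chi=1$, multiply the functional equation by $\prod_{v\in S}\zeta_v(s)$, and let $s$ tend to $0$. Then $(1-q_v^{-1})\zeta_v(s)\gamma(s,1)$ tends to $1$, and $\zeta_v(s)L_v(s,\Ad)^{-1}\gamma(s,\mu_v)^{-1}$ tends to $\mathcal E_v$.

Multiply the identity of Proposition \ref{Zagier} by $\mathfrak g(\chi)$. Since it holds for all $\chi$, it becomes an identity in $\C[\G]$:
\[
\tr(h)\,Z(\Fr)\,\Theta=\mathcal E_S\,Z'(\Fr)\sum_t\gamma_{\Ad}\gamma_{\eta_t}^{-1}\,\mathsf O_t\,\theta_{K_t}.
\]
Enlarge $E$, and multiply $c_3$ by common denominators of $Z$ and $Z'$. Note that $\mathcal E_S\in\oo$. By (\ref{bounded}) and Theorem \ref{Gross}, the product of the right-hand side with $c_3$ lies in $I^r$. Modulo $I^{r+1}$ we may replace the coefficient of each $\theta_{K_t}$ by its augmentation. Using Theorem \ref{HTF}, we get
\[
c_3\,\tr(h)\,Z(\Fr)\,\Theta\equiv\mathcal E_S\sum_tc_3O_t(h)\,\frac{L(0,\eta_t)}{o_{K_t}}\,R_{K_t}=c_3\,\mathcal E_S\,\Jac(h^\flat).
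\]

The twists $\pi_i$ have the same $W$ and $W_v^+$ as $\pi$, hence the same regulator. Choose one $c_0$ which works for all of them. By (A) and Proposition \ref{JacReg},
\[
c_0c_1\,\sel\,\Jac(h^\flat)=c_0c_1\,\tr(h)\,\Reg_{S,L}.
\]
By (B), $\tr(h)$ is $c_2$ times a unit. The theorem follows with $P=c_0c_1c_2c_3Z$.
\end{proof}

Let us explain the relation with the cyclotomic question studied in \cite{Ros}. Suppose that $S_p$ contains all the primes above $p$, that $Q=\emptyset$, and that $L$ runs through the layers of the cyclotomic $\Z_p$-extension. The elements $\Theta_{S,L}$ then define the $p$-adic $L$-function divided by $L(0,\Ad)$. Section \ref{secReg} makes sense for $\G=\Z_p$, and choices made there induce choices in every layer. In the limit, the coefficient of degree $r$ is therefore $\mathcal E_S\det(z+a\mathbf e^{-1}b)$. This determinant expresses the logarithmic derivatives of the $U_v$ in terms of the weight variables, as in Hida's description of Greenberg's $\mathcal L$-invariant \cite{Hid2}.

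\section{Application to the Selmer group}\label{secSel}

In this last section we prove Theorem \ref{StrTh}, so $S_p=\emptyset$. Its statement is not affected by enlarging $E$. We first bound the denominators from above, and then we choose primes for which the bound is attained.

\subsection{The upper bound}

Let $(Q,L)$ have level $n$, with $|Q|=r$. Then $P(\Fr)=P(1)$, and $\mathcal E_Q$ is a unit. Identify $\oo[\G]$ with $\oo[Y]/((1+Y)^{p^n}-1)$, where $\gamma_0=1+Y$. Then $\G_\oo=\oo/p^n$, and we lift $b$ and $z$ to matrices over $\oo$.

The number $\delta(Q,L)$ is the coefficient of $Y^r$ in $\sum\Theta_a(1+Y)^a$. In any multiple of $(1+Y)^{p^n}-1$, the coefficient of $Y^r$ is divisible by $p^n/r!$. So Theorem \ref{MainTh} gives, as soon as $p^n$ is divisible by $r!\,\sel\,P(1)$,
\[
\delta(Q,L)\equiv\mathcal E_Q\det(z+a\mathbf e^{-1}b)\pmod{\oo}.
\]
In the expansion of this determinant, each term involves at most $r$ distinct factors $\varpi^{-e_i}$. Hence $\varpi^{e_1+\cdots+e_r}\delta(Q,L)$ is integral.

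It remains to show that it can be a unit when $1\leq r\leq g$. Then $e_r>0$, so the terms which involve $z$ disappear modulo $\varpi$. By the Cauchy--Binet formula,
\begin{equation}\label{CB}
\varpi^{e_1+\cdots+e_r}\,\delta(Q,L)\equiv\mathcal E_Q\sum_J\det(a_{vi})_{v\in Q,\,i\in J}\,\det(b_{iv})_{i\in J,\,v\in Q}\pmod\varpi .
\end{equation}
The sum is over the sets $J$ of $r$ indices with $\sum_{i\in J}e_i=e_1+\cdots+e_r$. It is a multilinear form in the $2r$ vectors $a_{v\bullet},b_{\bullet v}\in\F^g$. This form is not zero, as one sees by taking the first $r$ standard basis vectors twice.

\subsection{The choice of the primes}

Let $\overline W=W[\varpi]$. Take as local conditions for $\overline W$ the inverse images of the $H^1_f(F_v,W)$. The resulting Selmer group is $\mathcal S=\Sel[\varpi]$, of dimension $g$. Let $\mathcal S^*\subset H^1(F,\overline W(1))$ be the dual Selmer group.

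In the Greenberg--Wiles formula \cite[Theorem 2.19]{DDT} the global terms vanish. The local term at a finite place is $\dim H^1_f(F_v,V)-\dim H^0(F_v,V)$. This is $[F_v:\Q_p]$ for $v\mid p$ and $0$ otherwise. Each real place gives $-1$. Hence $\dim\mathcal S^*=g$. The same count for $V$ shows that $H^1_f(F,V(1))=0$. The Bloch--Kato Selmer group of the lattice $\mathrm{ad}^0\rho(1)$ is torsion-free by (H2), so it is zero.

For a Taylor--Wiles prime $v$, the unramified cohomology groups of $\overline W$ and $\overline W(1)$ are one-dimensional. Localization thus gives linear forms $\mathrm{ev}_v$ on $\mathcal S$ and $\mathrm{ev}_v^*$ on $\mathcal S^*$, defined up to scalars.

\begin{lemma}\label{ab}
There are isomorphisms $\mathcal S^\vee\cong\F^g$ and $(\mathcal S^*)^\vee\cong\F^g$, independent of $Q$ and $L$, with the following property. If $L/F$ is totally ramified at $v\in Q$, then $\mathrm{ev}_v$ and $\mathrm{ev}_v^*$ correspond, up to non-zero scalars, to the reductions of $a_{v\bullet}$ and $b_{\bullet v}$.
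\end{lemma}
\begin{proof}
The $x_i$ restrict to a basis of $\mathcal S^\vee$, and $\eps_v$ restricts to $\mathrm{ev}_v$. This gives the first isomorphism.

Let $v$ be any Taylor--Wiles prime. By Poitou--Tate duality and the vanishing noted above, there is a class $y_v\in H^1(F,W)$ which satisfies the Bloch--Kato conditions away from $v$, and whose restriction to inertia at $v$ is non-zero and killed by $\varpi$. Then $\varpi y_v$ lies in $\Sel$. Let $\beta(v)$ be its image in $\Sel/\varpi\Sel$.

If $v\in Q$ is totally ramified in $L$, then $y_v$ defines an element of $\widetilde{\Sel}$ for which $\phi_v$ is non-zero and killed by $\varpi$, and the other $\phi_{v'}$ are zero. Evaluating the first relation of (\ref{abz}) on it gives
\[
b_{iv}\,\phi_v(\gamma_0)=\varpi^{e_i-1}x_i(\varpi y_v).
\]
So the $b_{iv}$ are, up to a common non-zero scalar, the coordinates of $\beta(v)$ in a fixed basis of $\Sel/\varpi\Sel$.

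A relation $\sum c_v\beta(v)=0$ holds if and only if there is a class in $H^1(F,\overline W)$ which has the same ramification as $\sum c_vy_v$ at these primes and satisfies the Selmer conditions elsewhere. By Poitou--Tate duality, this is equivalent to $\sum c_v\mathrm{ev}_v^*=0$, once each $\mathrm{ev}_v^*$ is normalized by local duality. The forms $\mathrm{ev}_v^*$ span $(\mathcal S^*)^\vee$, by Lemma \ref{Ceb} below. Hence $\mathrm{ev}_v^*\mapsto\beta(v)$ defines an injection $(\mathcal S^*)^\vee\to\Sel/\varpi\Sel$. Both spaces have dimension $g$.
\end{proof}

Let $F_n$ be the field obtained from $F(\mu_{p^n})$ by adjoining the $p^n$-th roots of all the $\Sigma$-units of $F$. The next lemma is a variant of the usual choice of Kolyvagin primes \cite[\S3.6]{MR}.

\begin{lemma}\label{Ceb}
There are spanning subsets $\mathcal B\subset\mathcal S^\vee$ and $\mathcal B^*\subset(\mathcal S^*)^\vee$ with the following property. Every element of $\mathcal B\times\mathcal B^*$ is equal, up to scalars, to $(\mathrm{ev}_v,\mathrm{ev}_v^*)$ for infinitely many Taylor--Wiles primes $v$ which split completely in $F_n$.
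\end{lemma}
\begin{proof}
By Dickson's theorem, the projective image of $\bar\rho$ is $\mathrm{PSL}_2(\F_0)$ or $\mathrm{PGL}_2(\F_0)$ for a finite field $\F_0$. Let $F'$ be the compositum of $F_n$ and of the field cut out by $\overline W$. Since $F_n/F$ is solvable, the commutator subgroup of $\mathrm{Gal}(F'/F_n)$ is $H=\mathrm{PSL}_2(\F_0)$. It is normal in $\mathrm{Gal}(F'/F)$. As $p\geq7$, we have $H^0(H,\overline W)=H^1(H,\overline W)=0$ \cite[Lemma 2.48]{DDT}. Therefore $\mathcal S$ and $\mathcal S^*$ inject into $\Hom(G_{F'},\overline W)$ and $\Hom(G_{F'},\overline W(1))$.

The image of $G_{F'}$ in $\Hom(\mathcal S,\overline W)\oplus\Hom(\mathcal S^*,\overline W(1))$ is an $\F_p[G_F]$-submodule. Over $\overline\F_p$, complex conjugation has determinant $1$ on the constituents of the first summand and $-1$ on those of the second. The two summands thus have no common constituent, and the image is the product of its two projections.

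Choose $\tau_0\in G_{F_n}$ whose projective image is $\diag(a,a^{-1})$, with $a\in\F_p^\times$ and $a^4\neq1$. Let $\mathrm{pr}$ denote the projection of $\overline W$, or of $\overline W(1)$, onto its one-dimensional space of $\tau_0$-coinvariants. For $\tau\in G_{F'}$, Chebotarev's theorem gives infinitely many primes $v$ with Frobenius $\tau\tau_0$ in the field cut out by all our classes. They are Taylor--Wiles primes which split completely in $F_n$. Up to scalars, both $\mathrm{ev}_v$ and $\mathrm{ev}_v^*$ are given by
\[
x\longmapsto\mathrm{pr}(x(\tau))+\mathrm{pr}(x(\tau_0)).
\]
As $\tau$ varies we obtain a product $\mathcal B\times\mathcal B^*$.

Suppose that a class $x$ is killed by all these forms. Then $\mathrm{pr}(x(G_{F'}))=0$. So the span of $x(G_{F'})$ is a proper submodule of an irreducible module, and $x=0$. Hence $\mathcal B$ and $\mathcal B^*$ span.
\end{proof}

\begin{proof}[Proof of Theorem \ref{StrTh}]
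Let $1\leq r\leq g$, and transport the multilinear form in (\ref{CB}) by the isomorphisms of Lemma \ref{ab}. A non-zero multilinear form does not vanish identically on a product of spanning sets. By Lemma \ref{Ceb} there is therefore a set $Q$ of $r$ Taylor--Wiles primes, outside $\Sigma$ and completely split in $F_n$, such that the form is non-zero at $(\mathrm{ev}_v,\mathrm{ev}_v^*)_{v\in Q}$.

For $v\in Q$ we have $q_v\equiv1\bmod p^n$, and all the $\Sigma$-units are $p^n$-th powers modulo $v$. Since $\Sigma$ generates the class group, class field theory gives a character $G_F\to\Z/p^n$ which is totally ramified at $v$, unramified elsewhere, and trivial at $\Sigma$. The sum of these $r$ characters cuts out a cyclic extension $L$ of degree $p^n$, totally ramified at every $v\in Q$. Thus $(Q,L)$ has level $n$.

By Lemma \ref{ab} and (\ref{CB}), the number $\varpi^{e_1+\cdots+e_r}\delta(Q,L)$ is a unit. Together with the upper bound, this proves the theorem for $r\leq g$. For $r>g$ the sum $e_1+\cdots+e_r$ no longer grows, and the result follows from the upper bound and the case $r=g$.
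\end{proof}

\end{document}
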